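# The representation homology of surfaces is Cohen–Macaulay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the representation homology algebra $\mathrm{HR}_*(\Sigma_g,G)$ of a closed orientable surface of any genus $g\ge1$, for every connected complex reductive group $G$. Each $\mathrm{HR}_i$ is a maximal Cohen–Macaulay module on the representation scheme, and it is an explicit module of functions with values in $\Lambda^i\mathfrak g^*$. This contains the vanishing conjecture of Berest, Ramadoss and Yeung and shows that its bounds are attained. The main step is that all Koszul homology modules of the commutator equations of a reductive Lie algebra are Cohen–Macaulay.

## 1. Introduction

We work over $\mathbb C$. Let $G$ be a connected reductive group of dimension $n$ and rank $r$, with Lie algebra $\mathfrak g$ and centre $Z(G)$. Let $\Sigma_g$ be a closed orientable surface of genus $g\geq1$, and put
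$$w:G^{2g}\to G,\qquad w(a_1,b_1,\dots,a_g,b_g)=\prod_j a_jb_ja_j^{-1}b_j^{-1}.$$
The representation scheme is $\mathrm{Rep}=w^{-1}(1)$. By [BRY2] (see also [BRY1, §5.2]), the representation homology is
$$\mathrm{HR}_*(\Sigma_g,G)=\mathrm{Tor}_*^{\mathcal O(G)}\big(\mathbb C,\mathcal O(G^{2g})\big).\tag{1}$$

### Previous results

Berest, Ramadoss and Yeung [BRY1, Theorem 1.3] proved that $\mathrm{HR}_i(\Sigma_g,G)=0$ for $i>n$. They conjectured vanishing for $i>r$ when $g=1$, and for $i>\dim Z(G)$ when $g\ge2$ [BRY1, Conjecture 1]. They proved these bounds at smooth points of $\mathrm{Rep}$, and noted that the case $g=1$, $G=GL_m$ follows from [BFR].

The strongest related results that I know of are the following.

* For $g\ge2$ and $G$ semisimple, $\mathrm{Rep}$ is a complete intersection with rational singularities (Herbig–Schwarz–Seaton [HSS], after Simpson, Aizenbud–Avni and Budur).
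* For $g=1$, Li, Nadler and Yun [LNY] computed the $G$-invariant part of $\mathrm{HR}_*$.
* Ginzburg [Gi] proved that the normalization of the commuting variety of $\mathfrak g$ is Cohen–Macaulay.
* Sempliner and Yang [SY] recently proved that the commuting schemes of $G$ and $\mathfrak g$ are normal and Cohen–Macaulay, settling the Artin–Hochster conjecture in characteristic zero and in large characteristic. This is a theorem about $\mathrm{HR}_0(\Sigma_1,G)$. Their proof uses Zhu's categorical local Langlands correspondence with modular coefficients.

By standard facts on Koszul homology, [SY] also controls the top nonzero homology module. Together with [AH], it gives the Cohen–Macaulay property in all degrees when the semisimple rank is at most two. We treat all degrees and all ranks.

### Results

The restriction $\mathcal O(G^{2g})\to\mathcal O(\mathrm{Rep})$ induces a $G$-equivariant homomorphism of graded algebras
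$$\varepsilon:\ \mathrm{HR}_*(\Sigma_g,G)\longrightarrow \mathrm{Tor}_*^{\mathcal O(G)}(\mathbb C,\mathcal O(\mathrm{Rep}))=\mathcal O(\mathrm{Rep})\otimes\Lambda^*\mathfrak g^*.$$
For a representation $\rho$, let $\mathfrak g^\rho$ and $(\mathfrak g^*)^\rho$ be the subspaces fixed by the image of $\rho$. We abbreviate "maximal Cohen–Macaulay" to MCM, and count the zero module as MCM.

**Theorem A.** *The scheme $\mathrm{Rep}$ is normal. Let $Y$ be any connected component and put $d=\dim Y-(2g-1)n$.*

1. *For every $i$, the $\mathcal O(Y)$-module $\mathrm{HR}_i(\Sigma_g,G)|_Y$ is MCM of rank $\binom di$. In particular, it is nonzero at every point of $Y$ if $0\le i\le d$, and it is zero if $i>d$.*
2. *The map $\varepsilon$ is injective, and it identifies*
$$\mathrm{HR}_i(\Sigma_g,G)=\big\{f:\mathrm{Rep}\to\Lambda^i\mathfrak g^*\ \text{regular}\ :\ f(\rho)\in\Lambda^i\big((\mathfrak g^*)^\rho\big)\ \text{for all }\rho\big\}.$$
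3. *The module $\mathrm{HR}_d|_Y$ is the canonical module of $Y$, and multiplication induces isomorphisms $\mathrm{HR}_i|_Y\cong\mathrm{Hom}(\mathrm{HR}_{d-i}|_Y,\mathrm{HR}_d|_Y)$.*
4. *If $g=1$, then $d=\operatorname{rank}\mathfrak g^\rho$ for any pair $\rho\in Y$ of semisimple elements. If $g\geq2$, then $d=\dim Z(G)$.*

*Hence $\mathrm{HR}_i(\Sigma_1,G)\ne0$ exactly for $0\le i\le r$. For $g\geq 2$, $\mathrm{HR}_i(\Sigma_g,G)\neq0$ exactly for $0\le i\le\dim Z(G)$.*

The main new content is (1)–(3) in genus one and positive degree. The case $g\ge2$ is a short deduction from [HSS]. The range of nonvanishing alone depends only on local dimensions, as we explain in §6.

The genus one case rests on a theorem about Lie algebras. Put $V=\mathfrak g\times\mathfrak g$, $S=\mathbb C[V]$ and $\kappa(x,y)=[x,y]$. Let $K(\mathfrak g)=S\otimes\Lambda^*\mathfrak g^*$ be the Koszul complex of $\kappa$. Let $I\subset S$ be the ideal generated by the components of $\kappa$, and let $C=\operatorname{Spec}S/I$.

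**Theorem B.** *The scheme $C$ is normal and irreducible of dimension $n+r$. For every $i$, $H_i(K(\mathfrak g))$ is an MCM module of rank $\binom ri$ on $C$. In other words, the commutator ideal is strongly Cohen–Macaulay.*

**Corollary C.** *Let $\mathfrak g\neq0$ be semisimple. Then $\mathrm{Sym}_S(I)\cong\bigoplus_k I^k$, this algebra is Cohen–Macaulay, and $\bigoplus_k I^k/I^{k+1}$ is Gorenstein. Every power $I^k$ equals the symbolic power $I^{(k)}$.*

We do not use [SY] or [LNY]. So the case $i=0$ also gives a short new proof of the Sempliner–Yang theorem over $\mathbb C$.

**Method.** Ginzburg studied pairs $x,y$ in a variable Borel subalgebra $\mathfrak b$, imposing the equation $[x,y]=0$ in the nilradical $\mathfrak n$. We impose it in $\mathfrak b$ instead. The $r$ redundant equations make the resulting complex self-dual with the same shift as $K(\mathfrak g)$. Pullback then has a transpose, and the two maps exhibit $K(\mathfrak g)$ as a direct summand. This is a form of the classical splitting by a trace map. It is analogous to the appearance of the structure sheaf as a summand of the coherent Springer sheaf in [BCHN].

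## 2. Two lemmas on Koszul complexes

For a section $s$ of a vector bundle $E$ of rank $e$, let $\mathrm{Kos}(E,s)$ be the complex with $\Lambda^iE^*$ in homological degree $i$ and differential the contraction $\iota_s$. The shift $[1]$ raises homological degree by one. Exterior multiplication gives
$$\mathcal Hom\big(\mathrm{Kos}(E,s),\det E^*[e]\big)\cong\mathrm{Kos}(E,s).\tag{2}$$

**Lemma 2.1.** *Let $f_1,\dots,f_n$ minimally generate a proper ideal $I$ of a noetherian local ring $(A,\mathfrak m)$. Let $\theta$ be an $A$-linear chain endomorphism of their Koszul complex $(K,\partial)$. If $\theta_0\in A$ is a unit, then $\theta$ is an automorphism.*

*Proof.* Put $\sigma=\theta-\theta_0\cdot\mathrm{id}$, so that $\sigma_0=0$. We show by induction that $\sigma_i$ has entries in $\mathfrak m$.

If this holds for $\sigma_{i-1}$, then $\partial\sigma_i=\sigma_{i-1}\partial$ has image in $\mathfrak mIK_{i-1}$. The map induced by $\partial$,
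$$K_i/\mathfrak mK_i\to IK_{i-1}/\mathfrak mIK_{i-1},\qquad e_J\mapsto\sum_{j\in J}\pm f_j\,e_{J\setminus j},$$
is injective, because the $f_j$ form a basis of $I/\mathfrak mI$. So $\sigma_i$ has entries in $\mathfrak m$. Hence every $\theta_i$ is invertible. ∎

**Lemma 2.2.** *Let $X$ be a smooth affine variety with trivial canonical bundle, $E$ a vector space, and $s:X\to E$ a morphism with zero scheme $Y$. Suppose that $Y$ is normal and that every $H_i=H_i(\mathrm{Kos}(E,s))$ is MCM on $Y$. Then restriction of cycles to $Y$ gives an isomorphism*
$$\varepsilon:H_i\xrightarrow{\ \sim\ }\{f\in\mathcal O(Y)\otimes\Lambda^iE^*:\ f(y)\in\Lambda^i(\operatorname{im}ds_y)^\perp\ \text{for all }y\in Y\}.$$
*On a component of $Y$ of codimension $c$, put $d=\dim E-c$. There $H_i$ has rank $\binom di$, $H_d\cong\omega_Y$, and multiplication gives $H_i\cong\mathrm{Hom}(H_{d-i},H_d)$.*

*Proof.* Boundaries vanish on $Y$. If $z$ is a cycle, differentiating $\iota_sz=0$ at $y\in Y$ gives $\iota_{ds_y(v)}z(y)=0$ for all $v\in T_yX$. So $\varepsilon$ is well defined and lands in the stated module.

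Near a smooth point of $Y$, some $c$ components of $s$ have independent differentials and generate the ideal of $Y$. After a change of frame by an invertible matrix of functions, we have $s=(s_1,\dots,s_c,0,\dots,0)$. It follows that the spaces $(\operatorname{im}ds_y)^\perp$ form a subbundle $N$ of rank $d$ over the smooth locus $Y^{sm}$, and that $\varepsilon$ identifies the algebra $H_*|_{Y^{sm}}$ with $\Lambda^*N$. The quotient of $E^*\otimes\mathcal O$ by $N$ is the conormal bundle, so $\det N\cong\omega_{Y^{sm}}$. Thus all assertions hold on $Y^{sm}$.

The complement of $Y^{sm}$ has codimension at least two. The modules $H_i$, $\omega_Y$ and $\mathrm{Hom}(H_{d-i},H_d)$ are reflexive, so each equals its module of sections over $Y^{sm}$. This proves the injectivity of $\varepsilon$ and the last sentence of the lemma.

Finally, let $f$ lie in the stated target. Then $f|_{Y^{sm}}=\varepsilon(z)$ for a section $z$ of $H_i$ over $Y^{sm}$. This section extends to $Y$, and $\varepsilon(z)=f$ by density. ∎

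## 3. Proof of Theorem B

If $\mathfrak g=\mathfrak z\oplus\mathfrak g'$ with $\mathfrak z$ the centre and $\mathfrak g'$ semisimple, then
$$K(\mathfrak g)=K(\mathfrak g')\otimes\mathbb C[\mathfrak z\times\mathfrak z]\otimes\Lambda^*\mathfrak z^*.$$
So we assume in this section that $\mathfrak g$ is semisimple and nonzero. Write $K=K(\mathfrak g)$. We identify quasi-coherent sheaves on $V$ with $S$-modules.

### 3.1. Borel pairs and Ginzburg's theorem

Fix a maximal torus $T$ with Weyl group $W$, and a Borel subalgebra $\mathfrak b=\mathfrak t\oplus\mathfrak n$. Put $\beta=\dim\mathfrak b$. Let $\mathcal B$ be the variety of Borel subalgebras, and put
$$\widetilde V=\{(\mathfrak b',x,y)\in\mathcal B\times V:\ x,y\in\mathfrak b'\}.$$
This variety is smooth of dimension $n+\beta$, and the projection $p:\widetilde V\to V$ is projective.

Let $\underline{\mathfrak n}\subset\underline{\mathfrak b}\subset\mathfrak g\otimes\mathcal O$ be the tautological bundles. The quotient $\underline{\mathfrak b}/\underline{\mathfrak n}$ is canonically the trivial bundle with fibre $\mathfrak t$. In particular, each positive root defines a linear function on every Borel subalgebra. The commutator is a section $\tilde\kappa$ of $\underline{\mathfrak n}$ on $\widetilde V$. Define
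$$K_{\mathfrak n}=\mathrm{Kos}(\underline{\mathfrak n},\tilde\kappa),\qquad K_{\mathfrak b}=\mathrm{Kos}(\underline{\mathfrak b},\tilde\kappa),\qquad Q=Rp_*K_{\mathfrak n},\qquad P=Rp_*K_{\mathfrak b}.$$

The one deep input to Theorem B is the acyclicity of Ginzburg's "DG resolution" of the normalized isospectral commuting variety (see [Gi, §1.4] for an overview).

**Theorem 3.1 (Ginzburg [Gi]).** *The complex $Q$ has homology only in degree $0$.*

To match conventions, we recall how this follows from Hodge theory. Let $\tilde{\mathfrak g}=\{(\mathfrak b',x):x\in\mathfrak b'\}$, which has trivial canonical bundle. The map
$$\nu:\tilde{\mathfrak g}\to\mathfrak g\times\mathfrak t,\qquad (\mathfrak b',x)\mapsto(x,\ x\bmod\mathfrak n')$$
is projective. It is semismall, because $\tilde{\mathfrak g}\to\mathfrak g$ is small. So the $D$-module direct image $\nu_+\mathcal O$ lies in degree $0$. By Saito's strictness theorem [Sa, Théorème 5.3.1], so does the associated graded complex of the filtered direct image.

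By Laumon's formula [La], that graded complex is the direct image of the Koszul complex of the codifferential of $\nu$. The codifferential is a section of the pullback of $T^*\tilde{\mathfrak g}$ to $\tilde{\mathfrak g}\times\mathfrak g^*\times\mathfrak t^*$. Use the exact sequence $0\to\underline{\mathfrak n}\to T^*\tilde{\mathfrak g}\to\underline{\mathfrak b}^*\to0$, and write covectors as $(y,-t)\in\mathfrak g\times\mathfrak t$ via the Killing form. The image of the section in $\underline{\mathfrak b}^*$ cuts out transversally the locus where $y\in\mathfrak b'$ and $t=y\bmod\mathfrak n'$. This locus is $\widetilde V$, and on it the section equals $\pm[x,y]\in\underline{\mathfrak n}$. Thus the graded complex is $Q$.

### 3.2. Duality and the homology of $P$

Put $\mathbb D=R\mathrm{Hom}_S(-,S)[n]$. By (2) there is an isomorphism $\delta_K:\mathbb DK\to K$.

The variety $\widetilde V$ is the total space of $\underline{\mathfrak b}\oplus\underline{\mathfrak b}$ over $\mathcal B$, and $\omega_{\mathcal B}=\det(\mathfrak g/\underline{\mathfrak b})^*\cong\det\underline{\mathfrak b}$. Hence
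$$\omega_{\widetilde V}\cong\det\underline{\mathfrak b}^*\cong\det\underline{\mathfrak n}^*.$$
Since $\dim\widetilde V-\dim V+n=\beta$, Grothendieck duality for $p$ reads
$$Rp_*R\mathcal Hom(F,\omega_{\widetilde V}[\beta])\cong\mathbb D(Rp_*F).$$
Applying (2) to the bundles $\underline{\mathfrak b}$ and $\underline{\mathfrak n}$, of ranks $\beta$ and $\beta-r$, we obtain
$$\delta_P:P\xrightarrow{\ \sim\ }\mathbb DP,\qquad\qquad Q[r]\cong\mathbb DQ.$$
By Theorem 3.1 we may regard $Q$ as a finitely generated $S$-module. The second isomorphism then gives
$$\mathrm{Ext}^j_S(Q,S)=0\qquad\text{for }j\ne n-r.\tag{3}$$

**Lemma 3.2.** *For all $i$, $H_i(P)\cong Q\otimes\Lambda^i\mathfrak t^*$ as $S$-modules.*

*Proof.* Contraction with $\tilde\kappa$ kills the trivial subbundle $\mathfrak t^*\otimes\mathcal O\subset\underline{\mathfrak b}^*$. The powers $F^j$ of the ideal it generates in $K_{\mathfrak b}$ are therefore subcomplexes, and
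$$F^j/F^{j+1}\cong K_{\mathfrak n}\otimes\Lambda^j\mathfrak t^*[j].$$
So $Rp_*(F^j/F^{j+1})$ is $Q\otimes\Lambda^j\mathfrak t^*$, placed in homological degree $j$. The differentials in the spectral sequence of this finite filtration increase $j$ and decrease homological degree. Hence they vanish. ∎

The restriction $\mathfrak g^*\otimes\mathcal O\to\underline{\mathfrak b}^*$ gives a map $p^*K\to K_{\mathfrak b}$. By adjunction and duality we get morphisms in the derived category
$$\varphi:K\to P,\qquad\qquad\psi=\delta_K\circ\mathbb D(\varphi)\circ\delta_P:P\to K.$$
We will show that $\psi\varphi$ is invertible at the origin.

### 3.3. The map $\varphi$ at regular semisimple pairs

Let $\Delta\subset\widetilde V$ be the closed set where $\alpha(x)=\alpha(y)=0$ for some positive root $\alpha$. Put $V^\circ=V\setminus p(\Delta)$, which is open. Let $C^\circ\subset V^\circ$ and $\widetilde C^\circ\subset p^{-1}(V^\circ)$ be the zero schemes of $\kappa$ and $\tilde\kappa$.

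Let $\mathfrak T^\circ\subset\mathfrak t\times\mathfrak t$ be the set of pairs $(x,y)$ such that no root vanishes on both $x$ and $y$. Its complement has codimension two.

If $(\mathfrak b',x,y)\notin\Delta$, then $x+cy$ is regular semisimple for some $c\in\mathbb C$, so it lies in exactly $|W|$ Borel subalgebras. Thus $p$ is quasi-finite over $V^\circ$, and hence finite over $V^\circ$.

Suppose in addition that $[x,y]=0$. Then $x$ and $y$ lie in the Cartan subalgebra $\mathfrak t'\subset\mathfrak b'$ centralizing $x+cy$, and no root of $\mathfrak t'$ vanishes on both. The fibre $p^{-1}(x,y)$ consists of the $|W|$ Borel subalgebras containing $\mathfrak t'$, and it does not meet $\Delta$. We therefore have a surjective morphism
$$G/T\times\mathfrak T^\circ\to\widetilde C^\circ,\qquad(hT,x,y)\mapsto \mathrm{Ad}(h)(\mathfrak b,x,y).\tag{4}$$

For $v\in C^\circ$, finiteness of $p$ gives
$$P\otimes\widehat{\mathcal O}_{V,v}=\bigoplus_{z\in p^{-1}(v)}P_z,\qquad P_z=K_{\mathfrak b}\otimes\widehat{\mathcal O}_{\widetilde V,z}.$$
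Let $\varphi_z:K\otimes\widehat{\mathcal O}_{V,v}\to P_z$ be the components of $\varphi$.

**Lemma 3.3.** *Each $\varphi_z$ is a quasi-isomorphism. The schemes $C^\circ$ and $\widetilde C^\circ$ are smooth, and $\widetilde C^\circ\to C^\circ$ is finite étale of degree $|W|$.*

*Proof.* Conjugation and the shears $(x,y)\mapsto(x+cy,y)$ preserve the construction of $\varphi$. So we may assume $z=(\mathfrak b,x_0,y_0)$ with $x_0,y_0\in\mathfrak t$ and $x_0$ regular. The map
$$\mathfrak n^-\times\mathfrak n\times\mathfrak t\times\mathfrak g\to V,\qquad(\xi,\eta,x,y)\mapsto\mathrm{Ad}(e^\xi e^\eta)(x,y)$$
is étale at $(0,0,x_0,y_0)$, so it gives formal coordinates on $V$ at $v$. The same formula with $y\in\mathfrak b$, and with Borel subalgebra $\mathrm{Ad}(e^\xi)\mathfrak b$, gives formal coordinates on $\widetilde V$ at $z$.

Trivialize $\mathfrak g\otimes\mathcal O$ and $\underline{\mathfrak b}$ using $\mathrm{Ad}(e^\xi e^\eta)$, and write $y=y_{\mathfrak t}+\sum y_\alpha e_\alpha$. The two sections become
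$$\kappa=\sum_{\alpha}\alpha(x)y_\alpha e_\alpha,\qquad\qquad\tilde\kappa=\sum_{\alpha>0}\alpha(x)y_\alpha e_\alpha.$$
Each $\alpha(x)$ is a unit. Setting all $y_\alpha$ and all exterior generators $e_\alpha^*$ to zero therefore maps both complexes quasi-isomorphically onto
$$\mathbb C[[\xi,\eta,x-x_0,y_{\mathfrak t}-y_0]]\otimes\Lambda^*\mathfrak t^*,$$
with zero differential. These maps are compatible with $\varphi_z$. This proves the first assertion, and taking $H_0$ proves the others. ∎

### 3.4. The splitting

**Proposition 3.4.** *After localization at $0\in V$, the morphism $\psi\varphi:K\to K$ is an isomorphism.*

*Proof.* Since $p$ is finite over $V^\circ$, we have $H_0(P)=p_*\mathcal O_{\widetilde C^\circ}$ there, and $H_0(\varphi)$ is pullback of functions. The trace form of a finite étale cover is perfect. So there is a unique $u\in\Gamma(\widetilde C^\circ,\mathcal O)$ such that, over $V^\circ$,
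$$H_0(\psi)(f)=\mathrm{Tr}_{\widetilde C^\circ/C^\circ}(uf).$$

*Step 1: $u$ vanishes nowhere.* Over an affine open subset $U\subset V^\circ$, functions on $p^{-1}(U)$ act on $K_{\mathfrak b}$, and hence on $P$ and $\mathbb DP$. The isomorphism (2) is $\mathcal O_{\widetilde V}$-linear. Grothendieck duality is natural in $F$ and compatible with restriction to $U$. Hence $H_0(\delta_P)$ commutes with this action.

After completion at $v\in C^\circ$, the map $H_0(\delta_P)$ is therefore linear over $\prod_z\widehat{\mathcal O}_{\widetilde V,z}$. In particular, it commutes with the idempotents of this ring. So it maps each summand $H_0(P_z)$ isomorphically onto $H_0(\mathbb DP_z)$, where the dual is now taken over $\widehat{\mathcal O}_{V,v}$.

By Lemma 3.3, $\mathbb D(\varphi_z)$ is an isomorphism. Thus $H_0(\psi)$ restricts to an isomorphism
$$H_0(P_z)=\widehat{\mathcal O}_{\widetilde C^\circ,z}\longrightarrow\widehat{\mathcal O}_{C^\circ,v}.$$
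When these two rings are identified by $p$, this map is multiplication by $u$. So $u(z)\neq0$.

*Step 2: $u$ is constant.* An invertible function on $G/T$ is constant, because an invertible function on the connected semisimple group $G$ is constant. An invertible function on $\mathfrak T^\circ$ is constant, because it and its inverse extend to $\mathfrak t\times\mathfrak t$. Since (4) is surjective and $\widetilde C^\circ$ is reduced, $u$ is a nonzero constant.

*Step 3: conclusion.* As $K$ is a bounded complex of free modules, $\psi\varphi$ is represented by a chain map $\theta:K\to K$. Its degree zero component is a polynomial $\theta_0\in S$, whose restriction to $C^\circ$ is $\mathrm{Tr}(u)=|W|u$. The origin lies in the closure of $\mathfrak T^\circ\subset C^\circ$, so
$$\theta_0(0)=|W|u\ne0.$$
Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, the $n$ components of $\kappa$ are linearly independent quadrics. They therefore minimally generate $I$ at the origin, and Lemma 2.1 applies. ∎

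By Proposition 3.4 and Lemma 3.2, the localization of $H_i(K)$ at the origin is a direct summand of that of $Q\otimes\Lambda^i\mathfrak t^*$. By (3), the modules $\mathrm{Ext}^j_S(H_i(K),S)$ with $j\neq n-r$ vanish at the origin. They are finitely generated and graded, so they vanish. Hence:

> Every nonzero $H_i(K)$ is a Cohen–Macaulay module of pure dimension $n+r$.

In particular, $C$ is Cohen–Macaulay of pure dimension $n+r$, and every $H_i(K)$ is MCM on $C$.

### 3.5. Normality

It is well known that $C$ is smooth in codimension one. We recall the argument, since §5 uses the same strata.

The Lie algebra $\mathfrak g$ is a finite union of irreducible locally closed Jordan classes $J$ [TY, Chapter 39]. For $x=x_s+x_n\in J$, let $\mathfrak l=\mathfrak g^{x_s}$, and let $c_J$ be the dimension of the centre of $\mathfrak l$. The pair $(\mathfrak l,x_n)$ is constant on $J$ up to conjugacy, and $\dim J=n-\dim\mathfrak g^x+c_J$. So
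$$C_J=\{(x,y)\in C:x\in J\}$$
is a vector bundle over $J$, and it is irreducible of dimension $n+c_J$.

The tangent space of $C$ at $(x,y)$ has dimension $n+\dim(\mathfrak g^x\cap\mathfrak g^y)$. Hence $C$ is smooth wherever $x$ or $y$ is regular.

If $c_J\ge r-1$, then $[\mathfrak l,\mathfrak l]$ is $0$ or $\mathfrak{sl}_2$, so $x$ is regular or semisimple. A semisimple $x$ commutes with some regular $y$. Thus every $C_J$ of codimension at most one meets the smooth locus, and the singular locus has codimension at least two.

By Serre's criterion $C$ is normal. It is a cone, hence connected, hence irreducible. Lemma 2.2 gives the ranks $\binom ri$. This proves Theorem B. ∎

**Remark 3.5.** Let $\mathfrak X$ be the normalized isospectral commuting variety. By [Gi, Corollary 1.5.1 and Theorem 1.5.2], the module $(\mathcal O(\mathfrak X)\otimes\Lambda^i\mathfrak t)^W$ is MCM. On the smooth locus of $C$, it is the $i$-th exterior power of the bundle of centralizers. By Theorem B and Lemma 2.2, $H_i(K)$ has the same two properties. Hence
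$$H_i(K)\cong(\mathcal O(\mathfrak X)\otimes\Lambda^i\mathfrak t)^W.$$

## 4. Proof of Theorem A

We first show that $\mathrm{Rep}$ is normal, that all $\mathrm{HR}_i$ are MCM, and that (4) of Theorem A holds.

### 4.1. Genus one

The following slice computation is of a standard kind, going back to Goldman and Millson in degree zero.

**Lemma 4.1.** *Let $\rho=(a,b)$ be a commuting pair of semisimple elements. Write $\mathfrak g=\mathfrak h\oplus\mathfrak m$, where $\mathfrak h=\mathfrak g^\rho$ and $\mathfrak m$ is the sum of the other joint eigenspaces of $\mathrm{Ad}\,a$ and $\mathrm{Ad}\,b$. Then $\mathfrak h$ is reductive. The completion of $\mathrm{HR}_*(\Sigma_1,G)$ at $\rho$ is isomorphic, as a graded algebra, to the completion of $H_*(K(\mathfrak h))\otimes\mathbb C[\mathfrak m]$ at the origin.*

*Proof.* The centralizer of a diagonalizable subgroup of $G$ is reductive, so $\mathfrak h$ is reductive. By (1), the completed representation homology is the Koszul homology of $F=\log\circ\,w$ on the formal neighbourhood of $\rho$ in $G^2$.

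Put $A=\mathrm{Ad}\,a$ and $B=\mathrm{Ad}\,b$. In the coordinates $(ae^x,be^y)$, the differentials of the orbit map and of $F$ are
$$\xi\mapsto\big((A^{-1}-1)\xi,\ (B^{-1}-1)\xi\big),\qquad (x,y)\mapsto A(1-B)x-B(1-A)y.$$
On each joint eigenspace in $\mathfrak m$, the first map is injective, the second is surjective, and their composite is zero. So they form an exact sequence $0\to\mathfrak m\to\mathfrak m^2\to\mathfrak m\to0$. Choose a complement $\mathfrak c\subset\mathfrak m^2$ to the image of the first map. Then
$$(\xi,x,y,c)\mapsto e^\xi\,(ae^{x+c_1},\ be^{y+c_2})\,e^{-\xi},\qquad\xi\in\mathfrak m,\quad x,y\in\mathfrak h,\quad c=(c_1,c_2)\in\mathfrak c,$$
gives formal coordinates on $G^2$ at $\rho$.

In these coordinates $F=\mathrm{Ad}(e^\xi)F_0(x,y,c)$, so $F$ and $F_0$ have isomorphic Koszul algebras. Since $a$ and $b$ commute with each other and centralize $\mathfrak h$,
$$F_0(x,y,0)=\log(e^xe^ye^{-x}e^{-y})\in\mathfrak h.$$
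Thus the $\mathfrak m$-component of $F_0$ vanishes for $c=0$, and its derivative in $c$ is invertible at the origin. Its coordinates therefore form a regular sequence generating the ideal of $\{c=0\}$. Dividing by this sequence, we reduce to the Koszul algebra of $\log(e^xe^ye^{-x}e^{-y})\in\mathfrak h$ over $\mathbb C[[\xi,x,y]]$.

This last expression is a Lie series with leading term $[x,y]$. Every Lie monomial of degree at least two in $x,y$ is a linear combination of terms $\mathrm{ad}(z_1)\cdots\mathrm{ad}(z_k)[x,y]$ with $z_j\in\{x,y\}$. Hence the series equals $M(x,y)[x,y]$, where $M$ is a power series with values in $\mathrm{End}(\mathfrak h)$ and $M(0,0)=1$. The change of frame $M$ identifies its Koszul algebra with that of $[x,y]$. ∎

Normality and depth can be checked after completion for schemes of finite type. So Lemma 4.1 and Theorem B show that at a semisimple pair $\rho$, the scheme $\mathrm{Rep}$ is normal and Cohen–Macaulay and all $\mathrm{HR}_i$ are MCM. They also give
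$$\dim_\rho\mathrm{Rep}=\dim\mathfrak m+\dim\mathfrak h+\operatorname{rank}\mathfrak h=n+\operatorname{rank}\mathfrak g^\rho.\tag{5}$$

Every nonempty closed $G$-stable subset of $\mathrm{Rep}$ contains a semisimple pair. Indeed, if $a$ and $b$ commute, their unipotent parts lie in a common maximal unipotent subgroup of the reductive group $Z_G(a_s,b_s)^\circ$. A cocharacter of that group contracts them to $1$. So $(a_s,b_s)$ lies in the orbit closure of $(a,b)$.

The locus where $\mathrm{Rep}$ fails to be normal or Cohen–Macaulay is closed and $G$-stable, so it is empty. The locus where $\mathrm{HR}_i$ is not MCM is then the support of $\bigoplus_{j>0}\mathrm{Ext}^j(\mathrm{HR}_i,\omega_{\mathrm{Rep}})$. It is also closed and $G$-stable, so it is empty.

Formula (5) gives $d=\operatorname{rank}\mathfrak g^\rho\le r$, with equality on the component of the trivial representation.

### 4.2. Genus at least two

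Let $G'$ be the derived group and $Z=Z(G)^\circ$. We use the following result of [HSS, §§1 and 7]: for $g\ge2$, the representation scheme $\mathrm{Rep}'$ of $\pi_1(\Sigma_g)$ in the semisimple group $G'$ is a complete intersection of pure dimension $(2g-1)\dim G'$ with rational singularities. In particular, it is normal.

The map $(Z\times G')^{2g}\to G^{2g}$ is finite, étale and surjective, and the preimage of $\mathrm{Rep}$ is $Z^{2g}\times\mathrm{Rep}'$. So $\mathrm{Rep}$ is normal and Cohen–Macaulay, of pure codimension $\dim G'$ in $G^{2g}$. This gives $d=\dim Z$.

The map $w$ takes values in $G'$. Choose local coordinates on $G$ at $1$ such that $\dim Z$ of them cut out $G'$. These pull back to zero under $w$. The other $\dim G'$ coordinates cut out $\mathrm{Rep}$, so they pull back to a regular sequence. By (1), every $\mathrm{HR}_i$ is locally free on $\mathrm{Rep}$, and hence MCM.

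### 4.3. End of the proof

Choose a morphism $\lambda:G\to\mathfrak g$ with $\lambda(1)=0$ and $d\lambda_1=\mathrm{id}$. Choose an affine neighbourhood $G_0$ of $1$ in which the zero scheme of $\lambda$ is the point $1$. On $G_0$, the complex $\mathrm{Kos}(\mathfrak g,\lambda)$ resolves $\mathbb C$.

Hence $\mathrm{HR}_*(\Sigma_g,G)$ is the Koszul homology of $s=\lambda\circ w$ on $X=w^{-1}(G_0)$, and $\varepsilon$ is restriction of cycles to $\mathrm{Rep}$. The variety $X$ is smooth and affine with trivial canonical bundle.

By Goldman's computation [Go], the cokernel of $dw_\rho$ is $H^2(\Sigma_g,\mathrm{Ad}\,\rho)$, which is the space of coinvariants of $\mathfrak g$. Equivalently,
$$(\operatorname{im}ds_\rho)^\perp=(\mathfrak g^*)^\rho.$$
Sections 4.1 and 4.2 verify the hypotheses of Lemma 2.2, and $n-\operatorname{codim}Y=\dim Y-(2g-1)n=d$. That lemma now gives parts (1)–(3) of Theorem A. ∎

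## 5. Proof of Corollary C

Write $\mu$ for the minimal number of generators. We use the following theorem of Herzog, Simis and Vasconcelos [HSV]. Let $I$ be an ideal of positive height in a Gorenstein ring. Suppose that its Koszul homology modules are Cohen–Macaulay, and that $\mu(I_{\mathfrak p})\le\operatorname{ht}\mathfrak p$ for all primes $\mathfrak p\supseteq I$. Then the symmetric and Rees algebras of $I$ coincide and are Cohen–Macaulay, and the associated graded ring is Gorenstein.

By Theorem B, $I$ is prime with Cohen–Macaulay Koszul homology, and $\mu(I_I)=\operatorname{ht}I=n-r$. We claim that
$$\mu(I_{\mathfrak p})<\operatorname{ht}\mathfrak p\qquad\text{for all primes }\mathfrak p\supsetneq I.\tag{6}$$

Choose $J$ such that $C_J$ contains a dense subset of the zero set of $\mathfrak p$, and choose $(x,y)$ in that subset. Then $\operatorname{ht}\mathfrak p\ge n-c_J$.

Each invariant polynomial $f$ on $\mathfrak g$ gives a syzygy $df_x([x,y])=0$ among the $n$ generators of $I$. Hence
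$$\mu(I_{\mathfrak p})\le n-\operatorname{rank}d\chi_x,$$
where $\chi:\mathfrak g\to\mathfrak g/\!/G$ is the quotient map.

Let $L$ be the Levi subgroup with Lie algebra $\mathfrak l=\mathfrak g^{x_s}$. The map $\mathfrak l/\!/L\to\mathfrak g/\!/G$ is étale at the image of $x_s$. So $\operatorname{rank}d\chi_x$ is at least the dimension of the span of the differentials at $x$ of the invariants of $\mathfrak l$. The linear invariants contribute $c_J$. If $x_n\ne0$, the Killing form of $[\mathfrak l,\mathfrak l]$ contributes one more.

This proves (6) unless $x$ is semisimple and $\operatorname{ht}\mathfrak p=n-c_J$. In that case $\mathfrak p$ is the generic point of $C_J$, which meets the smooth locus of $C$ because $x$ commutes with a regular element. Then $\mu(I_{\mathfrak p})=n-r<\operatorname{ht}\mathfrak p$. So (6) holds in all cases, and [HSV] gives the assertions on the Rees algebra and the associated graded ring.

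The positively graded algebra $\bigoplus I^k/I^{k+1}=\mathrm{Sym}_{S/I}(I/I^2)$ is Cohen–Macaulay, so all its associated primes have dimension $2n$. A prime of this algebra lying over $\mathfrak p\supsetneq I$ has dimension at most $\dim S/\mathfrak p+\mu(I_{\mathfrak p})$, which is less than $2n$ by (6). Hence each $I^k/I^{k+1}$ is torsion-free over $S/I$. It follows that each $I^k$ is $I$-primary, that is, $I^k=I^{(k)}$. ∎

## 6. The vanishing range for other two-dimensional complexes

The following elementary observation removes the smoothness hypothesis from the local bound for link complements in [BRY1, Theorem 1.4(2)], and shows that this bound is sharp.

**Proposition 6.1.** *Let $X$ be a finite connected 2-complex and $\rho:\pi_1(X)\to G$ any representation. Then $\mathrm{HR}_i(X,G)_\rho\neq0$ if and only if*
$$0\le i\le\dim_\rho\mathrm{Rep}_G(\pi_1X)-(1-\chi(X))\dim G.$$
*For a link complement in $\mathbb R^3$, the range is $0\le i\le\dim_\rho\mathrm{Rep}_G(\pi_1X)$.*

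*Proof.* We may assume that $X$ has one vertex, $m$ edges and $k$ two-cells. The derived representation functor preserves homotopy pushouts [BRY2], so
$$\mathrm{HR}_*(X,G)=\mathrm{Tor}_*^{\mathcal O(G^k)}(\mathbb C,\mathcal O(G^m)).$$
At $\rho$, this is the Koszul homology of $kn$ elements of a regular local ring. They generate a proper ideal of grade $q=mn-\dim_\rho\mathrm{Rep}_G(\pi_1X)$. By grade sensitivity and rigidity of Koszul homology [BH, §1.6], the homology is nonzero exactly in degrees $0,\dots,kn-q$. Now use $m-k=1-\chi(X)$.

A link complement in $\mathbb R^3$ is homotopy equivalent to a compact 3-manifold whose boundary consists of tori and one sphere. It is therefore homotopy equivalent to a finite 2-complex with $\chi=1$. ∎
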